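# Self-similar gelation for non-solvable coagulation kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling hypothesis at the gelation time for Smoluchowski's coagulation equation, for homogeneous kernels in a neighbourhood of $xy$. The degree of homogeneity $\lambda$ may be smaller than 2. Solutions converge, with a rate, to a unique nonnegative self-similar profile, and they lose mass as soon as their second moment has blown up. At that time the distribution has a power tail with exponent $\tau\approx\frac52-\frac34(2-\lambda)$, not the classical $(\lambda+3)/2$. If $K(x,1)/x$ stays close to 1 for $x\ge1$, the result holds for all initial data with finite moments of orders $0$ and $3+\eta$. For the other kernels, such as $(xy)^{\lambda/2}$, it holds for a large explicit set of data that includes monodisperse data.

## 1. Introduction

Smoluchowski's equation describes clusters of sizes $x,y>0$ that merge at rate $K(x,y)$. For nonnegative measures $f_t$ on $(0,\infty)$ it reads
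$$\frac{d}{dt}\langle\varphi,f_t\rangle=Q(f_t)[\varphi]:=\frac12\iint K(x,y)\,\Delta\varphi(x,y)\,f_t(dx)f_t(dy),\tag{1.1}$$
where $\Delta\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. Measures on $\mathbb N$ give the discrete equation. We write $M_q(f)=\int x^qf(dx)$.

For kernels homogeneous of degree $\lambda>1$, the mass $M_1$ typically starts to decrease at a finite *gelation time* $T$. The *scaling hypothesis* (see [14]) asserts that, as $t\uparrow T$,
$$f_t(x)\approx A\,s(t)^{-\tau}G\big(x/s(t)\big),\qquad s(t)\sim B\,(T-t)^{-\beta},$$
with $G$ and $\tau$ independent of the initial datum. Homogeneity forces $\beta=1/(1+\lambda-\tau)$, but no conservation law determines $\tau$.

### 1.1. Previous results

* For the solvable kernel $K=xy$, Menon and Pego [15] characterised all domains of attraction. Data with finite third moment converge to
$$G_0(x)=(2\pi)^{-1/2}x^{-5/2}e^{-x/2}.$$
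Rates and contraction estimates are in [18, 4]. These results rest on the Laplace transform.
* For non-solvable kernels, uniqueness of profiles [16] and the scaling hypothesis [5] are known for perturbations of the constant kernel, which do not gel.
* Gelation is known to occur for wide classes of kernels [12, 7, 9]. These works do not determine the asymptotic form of the solution at $T$.
* Hendriks, Ernst and Ziff [11] predicted $\tau=(\lambda+3)/2$. Lee's simulations [13] indicated a different value.
* Breschi and Fontelos [3] constructed self-similar solutions with an anomalous exponent for $(xy)^{\lambda/2}$, with $\lambda$ near 2. As noted in [2], their positivity rests on a formal argument. Eggers and Fontelos [6] computed the exponent by asymptotic and numerical methods.
* Bonacini, Niethammer and Velázquez [2] constructed positive profiles for the singular diagonal kernel of large homogeneity.

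To my knowledge, convergence to self-similar form at the gelation time has not been proved for any non-solvable homogeneous kernel.

### 1.2. The result

Let $\mathcal K_\varepsilon$ be the set of kernels $K=xy\,W(x,y)$, where $W>0$ is symmetric, $C^3$, homogeneous of degree $-\gamma\le0$, has $W(1,1)=1$, and satisfies
$$|x^j\partial_x^jW|\le\varepsilon W\quad(j=1,2,3),\qquad\quad W(x,1)\le1+\varepsilon\quad(x\ge1).\tag{K}$$
Thus $\lambda=2-\gamma$. We sometimes assume in addition
$$W(x,1)\ge1-\varepsilon\quad(x\ge1).\tag{L}$$
For $\lambda<2$ close to 2, the kernels
$$K_1=(xy)^{\lambda/2},\qquad K_2=(xy)^{\lambda-1}\Big(\frac{x+y}2\Big)^{2-\lambda}$$
belong to $\mathcal K_\varepsilon$ with $\varepsilon=C(2-\lambda)$. The family $K_2$, which joins the additive kernel to the multiplicative one, also satisfies (L).

A *solution* is a measurable family $(f_t)$ with $M_0+M_1$ locally bounded that satisfies (1.1), integrated in time, for all bounded measurable $\varphi$. Our kernels obey $K\le2(1+x)(1+y)$. Norris [17, §2 and Theorem 2.1] therefore gives the following facts.

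* $M_0$ and $M_1$ are nonincreasing along every solution.
* If $M_0(f_0)+M_2(f_0)<\infty$, there is a unique maximal solution on an interval $[0,T)$ with $M_2$ locally integrable, and $T\ge1/\langle2(1+x)^2,f_0\rangle$.
* This *strong solution* conserves mass. Every solution with the same datum agrees with it where both are defined.

Fix $\eta\in(0,1]$ and put $p=1+\eta$. For $f\ne0$ with $M_{\lambda-2/5}+M_{\lambda+p}<\infty$, define
$$m_q(f)=\frac{M_{\lambda+q}\,M_\lambda^{q-1}}{M_{\lambda+1}^q},\qquad S(f)=m_p(f)+m_{-2/5}(f).$$
These numbers do not change when $f$ is dilated or multiplied by a constant. We call such an $f$ *admissible* if **either** (L) holds **or** $S(f)\le e^{c_0/\varepsilon}$, where $c_0$ is the constant in the theorem below.

The *normalisation* $g$ of $f$ is defined by
$$s=\frac{M_3(f)}{M_2(f)},\qquad\langle\varphi,g\rangle=\frac{s^2}{M_2(f)}\langle\varphi(\cdot/s),f\rangle.\tag{1.2}$$
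It has $M_2(g)=M_3(g)=1$.

A *profile* is a measure $G\ge0$ with $M_2=M_3=1$ such that some $C^1$ family of positive multiples of dilates of $G$ satisfies (1.1), for $\varphi\in C_c^1(0,\infty)$, on a time interval. No exponent is prescribed.

**Theorem.** *For each $\eta\in(0,1]$ there are $\varepsilon_0,c_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$ and $K\in\mathcal K_\varepsilon$.*

**(i) Profile and exponent.** *There is exactly one admissible profile $G$. It generates a self-similar solution $s^{-\tau}G(x/s)$ with $s=\mathrm{const}\cdot(T-t)^{-\beta}$, where $\beta=1/(1+\lambda-\tau)$ and*
$$\tau=\frac52-\frac34(2-\lambda)+O(\varepsilon^2).$$

*Now let $f_0$ be admissible with $M_0(f_0)+M_{3+\eta}(f_0)<\infty$. Let $(f_t)_{t<T}$ be the strong solution, and define $s(t)$ and $g_t$ by (1.2).*

**(ii) Scaling.** *We have $T<\infty$. There are $A,B>0$ such that, as $t\uparrow T$,*
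$$s(t)\sim B(T-t)^{-\beta},\qquad M_2(f_t)\sim A\,s(t)^{3-\tau},\qquad x^2g_t\to x^2G\ \text{ weakly}.$$
*For each $\varphi\in C_c^3(0,\infty)$ we have $\langle\varphi,g_t-G\rangle=O\big((T-t)^{\eta/5}\big)$.*

**(iii) $T$ is the gelation time.** *Every solution with datum $f_0$ that is defined beyond $T$ has $M_1(f_t)<M_1(f_0)$ for all $t>T$.*

**(iv) Critical distribution.** *The limit $f_T=\lim_{t\uparrow T}f_t$ exists in total variation. There is $L>0$, independent of $f_0$, such that*
$$\int_0^Rx^2f_T(dx)\sim AL\,R^{3-\tau}\quad(R\to\infty),\qquad\int_0^\rho x^2G(dx)\sim L\,\rho^{3-\tau}\quad(\rho\to0).$$

For $K_1$ and $K_2$ the theorem gives
$$\tau=\frac{\lambda+3}2-\frac{2-\lambda}4+O\big((2-\lambda)^2\big).$$
So the prediction $\tau=(\lambda+3)/2$ at time $T$ is false for $\lambda<2$ close to 2. In particular, it is false for the discrete equation with kernel $(ij)^{\lambda/2}$ and monodisperse data.

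**Scope.** The result is perturbative in the kernel. Under (L) it is global in the data. The order $3+\eta$ cannot be replaced by an order below 3, even for $K=xy$ [15].

Without (L), and in particular for $K_1$, I do not treat all data. Admissibility then covers every datum supported in an interval $[x_0,\frac12e^{c_0/\varepsilon}x_0]$. It also covers any fixed datum with the stated moments once $\varepsilon$ is small.

### 1.3. Method

The strategy comes from the work of Alonso, Bagland, Cañizo, Lods and Throm [1] on the one-dimensional inelastic Boltzmann equation. They treat the change in homogeneity as a small parameter and prove bounds uniform in it. They then use the spectral gap of the solvable model, modulo its conserved moments. The remaining free parameter is fixed by the first-order variation of the kernel. In [1] that parameter is the temperature. Here it is the exponent $\tau$.

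There is a new obstacle. The profile $G_0$ has infinite mass, so the collision rate is infinite and a change of kernel is not a bounded perturbation. We therefore realise the spectral gap as a nonlinear contraction in a weighted $L^1$ norm of a third primitive. In this norm the unbounded part has a favourable sign for every kernel in the class. The distance is of Zolotarev type. Fournier and Laurençot [10] used $L^1$ estimates on primitives to prove well-posedness.

## 2. Preliminaries

Unless stated otherwise, constants $C,c>0$ depend only on $\eta$. We decrease $\varepsilon_0$ finitely many times.

Write $[x]=\max(x,1/x)$. Euler's identity and (K) give $\gamma\le2\varepsilon$. Put
$$r(x,y)=(x\wedge y)^\gamma W(x,y)=W\Big(\frac{x\vee y}{x\wedge y},1\Big).$$
From (K) we obtain
$$([x][y])^{-\varepsilon}\le W\le([x][y])^\varepsilon,\qquad([x][y])^{-\varepsilon}\le\Big(\frac{x\wedge y}{x\vee y}\Big)^\varepsilon\le r\le1+\varepsilon.\tag{2.1}$$

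Suppose that $|\varphi|+x|\varphi'|\le\Psi(x):=x^q+x^{q'}$, with $q,q'\in[1,4]$. For $y\le x$, estimate $\varphi(x+y)-\varphi(x)$ and $\varphi(y)$ separately. This gives
$$|\Delta\varphi|\le C\,\frac{x\wedge y}{x\vee y}\,\Psi(x\vee y),\qquad K|\Delta\varphi|\le C(x\wedge y)^\lambda\,\Psi(x\vee y).\tag{2.2}$$

The phrase "by cutoff" will mean the following. We multiply the test function by $\zeta_n\in C_c^\infty(0,\infty)$, where $\zeta_n=1$ on $[1/n,n]$ and $x^j|\zeta_n^{(j)}|\le C$ for $j\le3$, and then use dominated convergence.

A *regular solution* is a family of nonzero measures with $M_{\lambda-2/5}+M_{\lambda+p}$ locally bounded that satisfies (1.1) for $\varphi\in C_c^1(0,\infty)$. Its mass may be infinite. By (2.2) and cutoff, (1.1) then holds for all $\varphi\in C^1$ with
$$|\varphi|+x|\varphi'|\le \mathrm{const}\cdot(x^{\lambda-2/5}+x^{\lambda+p}).$$

**Lemma 1.** *If $f_0\neq0$ and $M_0(f_0)+M_{3+\eta}(f_0)<\infty$, then the strong solution is regular and $\int_0^TM_\lambda\,dt=\infty$.*

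*Proof.* Let $q\in[2,3+\eta]$ and $\varphi_n=x(x\wedge n)^{q-1}$. This is a linear function plus a bounded one. Since mass is conserved, it is a valid test function. For $y\le x$ we have $K\Delta\varphi_n\le Cy^\lambda\varphi_n(x)$. Gronwall's lemma and $n\to\infty$ give
$$M_q(f_t)\le M_q(f_0)\exp\Big(C\int_0^tM_\lambda\Big).$$
Since $M_\lambda\le M_0+M_2$ is locally integrable, the solution is regular.

If $T<\infty$ and $\int_0^TM_\lambda<\infty$, then $M_0+M_2$ is bounded, so the solution extends past $T$. This is impossible. If $T=\infty$, the integral diverges because $M_\lambda$ is nondecreasing. ∎

## 3. An absorbing set, uniform in the kernel

**Proposition 2.** *There are $c_0>0$, exponents $0<q_0<\dots<q_n=2/5$ and constants $Y,Y_0,\dots,Y_n\ge15$, depending only on $\eta$, such that the set*
$$\mathcal A=\{f:\ m_p\le Y,\ \ m_{-q_j}\le Y_j\ \text{ for }0\le j\le n\}$$
*has the following properties. Its elements are admissible. A regular solution that starts in $\mathcal A$ stays in $\mathcal A$. A regular solution with admissible datum and $\int M_\lambda\,dt=\infty$ enters $\mathcal A$.*

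*Proof.* **Step 1: moment equations.** Let $\pi$ be the probability measure $x^\lambda f/M_\lambda$, dilated to have mean 1. Then $m_q=\int x^q\pi(dx)$, so $m_p,m_{-2/5}\ge1$ and $S\ge2$.

Use the time $u$ given by $du=M_\lambda\,dt$. Testing (1.1) with $x^{\lambda+q}$ gives $\frac d{du}\log M_{\lambda+q}=I_q/m_q$, where
$$I_q=\iint r\,k_q\,d\pi\,d\pi,\qquad k_q=(x\vee y)^q\,\Phi\Big(\lambda+q,\frac{x\wedge y}{x\vee y}\Big),\qquad\Phi(\ell,v)=\frac{(1+v)^\ell-1-v^\ell}{2v}.$$
Hence
$$m_q'=I_q+\big((q-1)I_0-qI_1\big)m_q.\tag{3.1}$$

For $\ell\in[3/2,4]$ and $v\in(0,1]$ we have $\Phi\ge0$ and $0\le\partial_\ell\Phi\le C$. Moreover,
$$\Phi(2,v)=1,\qquad\Phi(3,v)=\tfrac32(1+v),\qquad\Phi(2+p,v)\le1+\tfrac p2+12v,$$
the last by Taylor's formula. Therefore $k_0$ and $k_1/(\frac32(x+y))$ lie in $[1-C\varepsilon,1]$. Using $m_{p-1}\le1$, we also get, for $0<q\le2/5$,
$$I_p\le(1+\varepsilon)\big((2+p)m_p+24\big),\qquad I_{-q}\le(1+\varepsilon)\iint(x\vee y)^{-q}\,d\pi\,d\pi.\tag{3.2}$$

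**Step 2: constants.** Let $Y=100/\eta$. If $m_p\le Y$, Hölder's inequality gives
$$\tfrac12\le\int_{x>1/2}x\,d\pi\le Y^{1/p}\,\pi(x>\tfrac12)^{1-1/p}.$$
So we can choose $n=n(\eta)$ such that $q_0=\frac25\,2^{-n}$ satisfies
$$m_p\le Y\ \Longrightarrow\ \pi(x>\tfrac12)\ge4q_0.\tag{3.3}$$
Put $q_j=2^jq_0$, $Y_0=6/q_0$, $Y_j=40Y_{j-1}^2$ and $\delta=\min(\eta,q_0)/10$.

Call a time *good* if $|I_0-1|\le\delta$ and $|I_1-3|\le\delta$. For small $\varepsilon$ the upper bounds on $I_0$ and $I_1$ always hold. Under (L) we have $r\ge1-\varepsilon$, so all times are good.

In general, $\int[x]^{2/5}d\pi\le S$ and $\int[x]^\eta x\,d\pi\le S$. Jensen's inequality for the probability measures $\pi$ and $x\pi$ gives
$$\int[x]^{-\varepsilon}d\pi\ge S^{-5\varepsilon/2},\qquad\int[x]^{-\varepsilon}x\,d\pi\ge S^{-\varepsilon/\eta}.$$
By (2.1), both $I_0$ and $I_1/3$ are at least $(1-C\varepsilon)S^{-C\varepsilon}$. Thus there is $c_1>0$ such that every time with $\varepsilon\log S\le c_1$ is good.

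**Step 3: differential inequalities.** At good times, (3.1) and (3.2) give
$$m_p'\le25-\tfrac\eta2m_p,\tag{3.4}$$
$$m_{-q}'\le(1+\varepsilon)\iint(x\vee y)^{-q}\,d\pi\,d\pi-(1-2q-2\delta)\,m_{-q}.$$
The double integral is bounded by each of the three quantities
$$m_{-q},\qquad\pi(x\le\tfrac12)\,m_{-q}+2,\qquad m_{-q/2}^2.$$
The first bound gives $m_{-2/5}'\le m_{-2/5}$, and hence $S'\le25+S\le14S$. The other two, together with (3.3), give
$$m_{-q_0}'\le3-q_0\,m_{-q_0}\qquad\text{if }m_p\le Y,\tag{3.5}$$
$$m_{-q_j}'\le2Y_{j-1}^2-\tfrac1{10}m_{-q_j}\qquad\text{if }m_{-q_{j-1}}\le Y_{j-1}.\tag{3.6}$$

Each of (3.4)–(3.6) has the form $m'\le A'-B'm$, and the corresponding threshold in $\mathcal A$ is $2A'/B'$. So, while times are good, the $n+2$ constraints defining $\mathcal A$ become true one after another and then remain true.

Each stage lasts at most $C\log S$, with $S$ evaluated at the start of that stage. Since $S'\le14S$, it follows that $S(u)\le S(0)^{C_1}$ as long as all earlier times are good. Here $C_1\ge1$ depends only on $\eta$.

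Take $c_0=c_1/(2C_1)$. By continuity of $S$, all times are then good for an admissible datum. Finally, choose $\varepsilon_0$ so that $Y+Y_n\le e^{c_0/\varepsilon_0}$. ∎

## 4. Contraction of the normalised flow

### 4.1. The flow

Let $\mathcal A_1=\{g\in\mathcal A:M_2=M_3=1\}$. For $g\in\mathcal A_1$ write $\nu=x^2g$. This is a probability measure with mean 1.

On $\mathcal A$ we have $c\le m_q\le C$ for $-2/5\le q\le p$. The lower bound follows from (3.3) if $q\ge0$, and from Jensen's inequality if $q<0$. Now use the identity
$$M_{\lambda+q}=M_\lambda\,(M_{\lambda+1}/M_\lambda)^q\,m_q,$$
first with $q=\gamma$ and $q=1+\gamma$, and then with general $q$. On $\mathcal A_1$ it gives
$$c\le M_\ell(g)\le C\quad(\lambda-\tfrac25\le\ell\le\lambda+p),\qquad\int\big(x^{-2/5}+x^{1+3\eta/4}\big)\,d\nu\le C.\tag{4.1}$$
Consequently $\mathcal A_1$ is compact for weak convergence of $\nu$. Indeed, the family is tight, the intermediate moments are continuous, and the two extreme moments are lower semicontinuous.

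Define
$$a(g)=Q(g)[x^2]=\iint W\,d\nu\,d\nu,\qquad a(g)+b(g)=Q(g)[x^3]=3\iint xW\,d\nu\,d\nu.$$
By (2.1),
$$|W-1|\le([x][y])^\varepsilon-1\le C\varepsilon([x][y])^{\eta/8}.\tag{4.2}$$
So on $\mathcal A_1$ we have $a=1+O(\varepsilon)$, $b=2+O(\varepsilon)$ and, similarly, $\int[x]^\gamma d\nu=1+O(\varepsilon)$.

For a regular solution, introduce the time $\sigma$ by $d\sigma=M_2(f_t)s^{-\gamma}dt$. Then
$$\frac{d\log M_2(f)}{d\sigma}=a(g),\qquad\frac{d\log s}{d\sigma}=b(g),\qquad M_\lambda(f)\,dt=M_\lambda(g)\,d\sigma.\tag{4.3}$$
Differentiating (1.2) gives the autonomous equation
$$\frac d{d\sigma}\langle\varphi,g\rangle=\mathcal N(g)[\varphi]:=Q(g)[\varphi]-a(g)\langle\varphi,g\rangle-b(g)\langle x\varphi'-2\varphi,g\rangle.\tag{4.4}$$
It holds for $\varphi\in C^1$ with $|\varphi|+x|\varphi'|\le\mathrm{const}\cdot(x^2+x^3)$. Note that $\mathcal N(g)[x^2]=\mathcal N(g)[x^3]=0$.

### 4.2. The weight

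Fix $g_1,g_2\in\mathcal A_1$. A bar denotes the average over these two measures, as in $\bar g,\bar\nu,\bar a,\bar b$. Put $\theta=\eta/2$. For $w\in C^1(0,\infty)$ define
$$\mathcal Bw(z)=\int W(z,y)\Big(\frac1y\int_z^{z+y}\big(xw'(x)+4w(x)\big)dx\Big)\bar\nu(dy)-(\bar a+2\bar b)\,w(z)-\bar b\,zw'(z).$$
As we shall see, this is the main part of the dual equation for $g_1-g_2$, differentiated three times.

**Lemma 3.** *There is $\kappa=\kappa(\eta)\in(0,1)$ such that $\omega(z)=z^{\theta-1}+\kappa z^{-9/4}$ satisfies*
$$\mathcal B\omega\le-\big(\tfrac34\theta-C\varepsilon\big)\omega.$$

*Proof.* Let $\omega_0=z^{\theta-1}$ and $\omega_1=z^{-9/4}$. Both are decreasing. For $w=z^k$ we have $zw'+4w=(k+4)w$, and the last two terms of $\mathcal Bw$ equal $-(\bar a+(k+2)\bar b)w$.

By (2.1), $\int W(z,y)\bar\nu(dy)\le(1+C\varepsilon)\max(1,z^{-\gamma})$. Hence
$$\mathcal B\omega_0\le\Big((3+\theta)(1+C\varepsilon)\max(1,z^{-\gamma})-(3+2\theta)+C\varepsilon\Big)\omega_0\le-\theta\omega_0+C\varepsilon(\omega_0+\omega_1).$$
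The last step uses $z^{-\gamma}-1\le\gamma/z$ and $\omega_0/z\le\omega_1$ for $z\le1$.

The average of $\omega_1$ over $[z,z+y]$ is at most $\omega_1(z)\min(1,z/y)$. Also
$$(z\wedge y)^{-\gamma}\min(1,z/y)\le z^{1/4}y^{-1/4-\gamma}.$$
So (2.1) and (4.1) give
$$\mathcal B\omega_1\le Cz^{-2}-(\tfrac12-C\varepsilon)\omega_1\le C_2\,\omega_0-(\tfrac38-C\varepsilon)\omega_1,$$
with $C_2=C_2(\eta)\ge1$. Take $\kappa=\theta/(4C_2)$, and note that $\frac34\theta\le\frac38$. ∎

### 4.3. The distance

Let $h=x(g_1-g_2)$, and define
$$H(z)=\frac12\int(x-z)_+^2\,h(dx),\qquad d(g_1,g_2)=\int_0^\infty\omega\,|H|\,dz.$$
The function $H$ is $C^1$. Since $\int x\,dh=\int x^2dh=0$, we also have
$$H(z)=\frac12\int\big(z^2-(z-x)_+^2\big)\,dh,\qquad H'(z)=-\int(x-z)_+\,dh=\int(x\wedge z)\,dh.$$
Thus $|H|+z|H'|$ is bounded both by $2\int_{x>z}x^2\,d|h|$ and by $2z\int(x\wedge z)\,d|h|$. By (4.1),
$$|H|+z|H'|\le C\min\big(z^{7/5},z^{-3\eta/4}\big).$$
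Consequently
$$\int_0^\infty(1+z^{-\gamma})\,\omega\,\big(|H|+z|H'|\big)\,dz\le C.\tag{4.5}$$

Put $\Omega(x)=x^{-1/4}+x^{1+\theta}$. This is comparable to $x^2\omega(x)$. We claim that
$$\langle\chi,h\rangle=\int_0^\infty\chi'''H\,dz\qquad\text{if }\chi\in C^3\text{ and }x^j|\chi^{(j)}|\le\mathrm{const}\cdot x\,\Omega\ \ (0\le j\le3).\tag{4.6}$$
For compactly supported $\chi$ this is Taylor's formula. The general case follows by cutoff, using (4.1) and (4.5).

Hence $d$ is a bounded metric on $\mathcal A_1$. Weak convergence of $\nu$ implies pointwise convergence of $H$, and so convergence in $d$ by domination. Therefore $(\mathcal A_1,d)$ is compact, and $d$ metrises weak convergence of $\nu$.

### 4.4. The main estimate

Let $\varphi_z(x)=\frac12x(x-z)_+^2$, so that $H(z)=\langle\varphi_z,g_1-g_2\rangle$. Define
$$D(z)=\mathcal N(g_1)[\varphi_z]-\mathcal N(g_2)[\varphi_z].$$
This function is bounded, since $|\varphi_z|+x|\varphi_z'|\le2x^3$.

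**Proposition 4.** *Let $g_1,g_2\in\mathcal A_1$ and $d=d(g_1,g_2)$. Then*
$$|a(g_1)-a(g_2)|+|b(g_1)-b(g_2)|\le C\varepsilon\,d,\tag{4.7}$$
$$\int\omega|D|\,dz\le C,\qquad\int\omega\,\operatorname{sgn}(H)\,D\,dz\le-\frac\eta4\,d.\tag{4.8}$$

*Proof.* **Step 1: the collision term.** Let $\varphi\in C^4(0,\infty)$ satisfy
$$x^j|\varphi^{(j)}|\le Cx^2\Omega\quad(0\le j\le3),\qquad\varphi^{(4)}\text{ compactly supported in }(0,\infty).\tag{4.9}$$
Set $\Gamma(x,y)=\Delta\varphi(x,y)/y$. By symmetry,
$$Q(g_1)[\varphi]-Q(g_2)[\varphi]=\langle\psi,h\rangle,\qquad\psi(x)=\int W(x,y)\,\Gamma(x,y)\,\bar\nu(dy).$$
We claim that
$$x^i|\partial_x^i\Gamma(x,y)|\le Cx\,\Omega(x\vee y)\qquad(i=0,1,2).\tag{4.10}$$
For $i=0$ this is (2.2). For $i\ge1$, $\partial_x^i\Gamma$ is the average of $\varphi^{(i+1)}$ over $[x,x+y]$. The average of $\Omega$ over that interval is at most $C\Omega(x\vee y)$, which gives the case $i=1$. If $i=2$ and $y\le x$, use $|\varphi'''|\le C\Omega/x$. If $i=2$ and $y>x$, then
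$$x|\partial_x^2\Gamma|=\frac xy\,|\varphi''(x+y)-\varphi''(x)|\le C\frac xy\big(\Omega(x)+\Omega(y)\big)\le C\Omega(y),$$
because $x\Omega(x)$ is increasing. This proves (4.10). It also holds for $i=3$, with a constant depending on $\varphi$, because $\partial_x^3\Gamma$ is bounded and vanishes for large $x$.

Next, $W\le2(1+x^{-\gamma})(1+y^{-\gamma})$ and $\Omega(x\vee y)\le C(1+x)^{1+\theta}\Omega(y)$. With (4.1) this gives
$$\int W(x,y)\,\Omega(x\vee y)\,\bar\nu(dy)\le C\,\Omega(x).\tag{4.11}$$
So we may differentiate $\psi$ three times under the integral and apply (4.6) to it. By (K), (4.10) and (4.11), the terms of $\psi'''$ in which some derivative falls on $W$ are bounded by $C\varepsilon x^{-2}\Omega\le C\varepsilon\omega$. These terms involve only $i\le2$. Therefore
$$\Big|Q(g_1)[\varphi]-Q(g_2)[\varphi]-\int H(z)\int W(z,y)\Big(\frac1y\int_z^{z+y}\varphi^{(4)}\Big)\bar\nu(dy)\,dz\Big|\le C\varepsilon\,d.\tag{4.12}$$
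Taking $\varphi=x^2$ and $\varphi=x^3$ proves (4.7).

**Step 2: identification of $D$.** Let $w\in C_c^\infty(0,\infty)$ with $|w|\le\omega$. Define $\chi_w$ by
$$\chi_w'''=w,\qquad\chi_w'(1)=\chi_w''(1)=0,\qquad\chi_w(0+)=0.$$
Integrating gives $x^j|\chi_w^{(j)}|\le Cx\Omega$ for $j\le3$. So $\varphi=x\chi_w$ satisfies (4.9), with $\varphi^{(4)}=xw'+4w$.

This $\varphi$ differs from $\int w(z)\varphi_z\,dz$ by a combination of $x^2$ and $x^3$, on which $\mathcal N$ vanishes. By Fubini's theorem,
$$\int wD\,dz=\mathcal N(g_1)[x\chi_w]-\mathcal N(g_2)[x\chi_w].\tag{4.13}$$
Apart from the collision terms, the right side equals
$$-\bar a\langle\chi_w,h\rangle-\bar b\langle x\chi_w'-\chi_w,h\rangle-\big(a(g_1)-a(g_2)\big)\langle\varphi,\bar g\rangle-\big(b(g_1)-b(g_2)\big)\langle x\varphi'-2\varphi,\bar g\rangle.$$
The last two terms are $O(\varepsilon d)$, by (4.7) and (4.1). To the first two we apply (4.6), noting that $(x\chi_w'-\chi_w)'''=xw'+2w$. Together with (4.12), this gives
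$$\Big|\int wD\,dz-\int H\,\mathcal Bw\,dz\Big|\le C\varepsilon\,d.\tag{4.14}$$

**Step 3: Kato's inequality.** Let $F$ be $H$ or $|H|$. Put $P_y(z)=W(z,y)F(z)$ and $J_y(z)=zP_y(z)$, both extended by zero to $z\le0$. We have
$$\frac1y\int_z^{z+y}(xw'+4w)\,dx=z\,\frac{w(z+y)-w(z)}y+w(z+y)+3\int_0^1w(z+vy)\,dv.$$
Hence $\int F\,\mathcal Bw=\int w\,\mathcal B^*F$ for $w\in C_c^\infty(0,\infty)$, where
$$\mathcal B^*F(z)=\int\Big(\frac{J_y(z-y)-J_y(z)}y+P_y(z-y)+3\int_0^1P_y(z-vy)\,dv\Big)\bar\nu(dy)-(\bar a+2\bar b)F+\bar b\,(zF)'.$$

We check that these integrals converge. The function $J_y$ is locally absolutely continuous on $\mathbb R$, so the difference quotient equals $-\int_0^1J_y'(z-vy)\,dv$. Moreover,
$$|P_y(z)|+|J_y'(z)|\le C(1+y^{-\gamma})(1+z^{-\gamma})\big(|H|+z|H'|\big).$$
Since $\omega$ is decreasing, shifts to the right do not increase the $L^1(\omega)$ norm. Thus (4.1) and (4.5) give absolute convergence, and $\int\omega|\mathcal B^*F|\le C$.

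Taking the supremum over $w$ in (4.14) now yields
$$\int\omega\,|D-\mathcal B^*H|\,dz\le C\varepsilon\,d.$$
This proves the first half of (4.8).

In $\mathcal B^*$ every shifted term has a positive coefficient. Therefore $\operatorname{sgn}(H)\,\mathcal B^*H\le\mathcal B^*|H|$ almost everywhere. The duality identity extends to $w=\omega$ by cutoff, since $|\mathcal B(\zeta_n\omega)|\le C(1+z^{-\gamma})\omega$. By Lemma 3,
$$\int\omega\,\operatorname{sgn}(H)\,D\,dz\le\int|H|\,\mathcal B\omega\,dz+C\varepsilon d\le-\big(\tfrac34\theta-C\varepsilon\big)d\le-\frac\eta4\,d.\qquad∎$$

**Corollary 5.** *Two solutions of (4.4) with values in $\mathcal A_1$ satisfy*
$$d\big(g_1(\sigma),g_2(\sigma)\big)\le e^{-\eta\sigma/4}\,d\big(g_1(0),g_2(0)\big).$$

*Proof.* For each $z$, $H$ is Lipschitz in $\sigma$ with $\partial_\sigma H=D$. So $\partial_\sigma|H|=\operatorname{sgn}(H)D$ for almost every $\sigma$. Integrate against $\omega$, and use Fubini's theorem, (4.8) and Gronwall's lemma. ∎

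## 5. Proof of the theorem

### 5.1. Existence and uniqueness of the profile

The datum $\delta_1$ lies in $\mathcal A$. By Lemma 1, Proposition 2, (4.1) and (4.3), its normalised solution $g(\sigma)$ is defined and lies in $\mathcal A_1$ for all $\sigma\ge0$. Corollary 5 gives
$$d\big(g(\sigma+\sigma'),g(\sigma)\big)\le Ce^{-\eta\sigma/4}\qquad(\sigma'\ge0).$$
So $g(\sigma)$ converges to some $G\in\mathcal A_1$. For $\varphi\in C_c^1(0,\infty)$, the map $g\mapsto\mathcal N(g)[\varphi]$ is continuous on $\mathcal A_1$, by (2.2) and (4.1). Hence $\mathcal N(G)=0$.

By (4.4), every admissible profile $G'$ satisfies $\mathcal N(G')=0$. Conversely, a normalised admissible $G'$ with $\mathcal N(G')=0$ generates a regular solution with normalisation $G'$. It is given by
$$M_2=e^{a\sigma},\qquad s=e^{b\sigma},\qquad dt=e^{-(a-\gamma b)\sigma}d\sigma\qquad(\sigma\ge0),\tag{5.1}$$
where $a=a(G')$ and $b=b(G')$. In particular, $G$ is an admissible profile.

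For any admissible profile $G'$, the solution (5.1) has $\int M_\lambda\,dt=\infty$ by (4.3). So it enters $\mathcal A$. Since $\mathcal A$ is scale invariant, $G'\in\mathcal A_1$. Corollary 5 then gives $G'=G$.

Put $a_*=a(G)$, $b_*=b(G)$, and
$$\alpha=\frac{a_*}{b_*},\qquad\tau=3-\alpha,\qquad\beta=\frac1{\alpha-\gamma}=\frac1{1+\lambda-\tau}.$$
Then (5.1) is the self-similar solution described in (i).

### 5.2. The exponent

The measure $\nu_0=x^2G_0$ is the law of $Z^2$, where $Z$ is a standard Gaussian. As $\gamma\to0$,
$$m_p(G_0)\to\mathbb E|Z|^{2p}\le3,\qquad m_{-q_j}(G_0)\to\mathbb E|Z|^{-2q_j}\le\mathbb E|Z|^{-4/5}<5.$$
So $G_0\in\mathcal A_1$ for small $\varepsilon$.

Let $\mathcal N^0$ denote $\mathcal N$ for the kernel $xy$. Since $G_0$ is the profile for that kernel [15], we have $\mathcal N^0(G_0)=0$. For $|w|\le\omega$, (2.2) gives $|\Delta(x\chi_w)|\le Cxy\,\Omega(x\vee y)$. Since $\nu_0$ has finite moments of every order above $-1/2$, (4.2) gives
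$$\big|\mathcal N(G_0)[x\chi_w]\big|=\big|(\mathcal N-\mathcal N^0)(G_0)[x\chi_w]\big|\le C\varepsilon.$$

Apply Proposition 4 to the pair $G,G_0$. By (4.13), $\int\omega|D|\le C\varepsilon$. Then (4.8) and (4.7) yield
$$d(G,G_0)\le C\varepsilon,\qquad|a_*-a(G_0)|+|b_*-b(G_0)|\le C\varepsilon^2.\tag{5.2}$$

The ratio $b(G_0)/a(G_0)$ can be computed exactly. Integration by parts gives $\int(x-1)F\,d\nu_0=2\int xF'\,d\nu_0$ for $F=W(\cdot,y)$. By symmetry and Euler's identity,
$$\iint(x-1)W\,d\nu_0\,d\nu_0=\iint(x\partial_x+y\partial_y)W\,d\nu_0\,d\nu_0=-\gamma\,a(G_0).$$
Hence $a(G_0)+b(G_0)=3(1-\gamma)\,a(G_0)$. Therefore
$$\alpha=\frac1{2-3\gamma}+O(\varepsilon^2)=\frac12+\frac34\gamma+O(\varepsilon^2).$$
This completes the proof of (i).

### 5.3. Convergence

In this subsection constants may depend on $f_0$ and $K$. By Lemma 1 and Proposition 2, $f_t$ enters $\mathcal A$ and stays there. By (4.1) and (4.3), $\sigma\to\infty$ as $t\uparrow T$. Corollary 5 gives $d(g,G)=O(e^{-\eta\sigma/4})$.

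By (4.7), $a(g)-a_*$ and $b(g)-b_*$ are integrable in $\sigma$. So (4.3) gives
$$M_2(f)\sim A_1e^{a_*\sigma},\qquad s\sim A_2e^{b_*\sigma},$$
with $A_1,A_2>0$. We have $dt/d\sigma=s^\gamma/M_2$, and $0<a_*-\gamma b_*\le5/4$ for small $\varepsilon$. It follows that $T<\infty$ and
$$T-t\sim A_3e^{-(a_*-\gamma b_*)\sigma},\qquad A_3>0.$$
This gives the asymptotics of $s$ and $M_2$ in (ii), and also $d(g_t,G)=O((T-t)^{\eta/5})$. The remaining statements of (ii) follow from Section 4.3.

### 5.4. Loss of mass

We use a concave test function, in the spirit of [7, 9]. Suppose that a solution has $M_1(f_{T'})=M_1(f_0)$ for some $T'>T$. Then $M_1$ is constant on $[0,T']$. For $R>0$ put
$$\xi(x)=\min\big(x,\sqrt{Rx}\big),\qquad V(t)=\langle x-\xi,f_t\rangle.$$
Then $-\Delta\xi\ge0$. For $x,y\in E_k=[2^kR,2^{k+1}R)$ with $k\ge0$, we have $-\Delta\xi\ge cR\,2^{k/2}$. By (2.1),
$$-K\Delta\xi\ge cR^{1-\gamma}\,2^{k/4}\,xy\qquad\text{on }E_k\times E_k.$$
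Let $N_k=\int_{E_k}x\,df_t$. The Cauchy–Schwarz inequality gives
$$\sum_k2^{k/4}N_k^2\ge c\Big(\sum_kN_k\Big)^2\ge cV^2.$$

Test (1.1) with the bounded concave function $\xi\wedge n$ and let $n\to\infty$. Fatou's lemma and conservation of mass give
$$V(t')\ge V(t)+cR^{1-\gamma}\int_t^{t'}V^2\qquad(0\le t\le t'\le T').$$
Since $V\le M_1(f_0)$, comparison with the Riccati equation gives
$$R^{1-\gamma}V(t)\le\frac C{T'-T}\qquad\text{for all }t<T\text{ and }R>0.\tag{5.3}$$

Now take $R=s(t)/8$. Since $x-\xi\ge x/2$ for $x\ge4R$,
$$R^{1-\gamma}V(t)\ge c\,M_2(f_t)\,s(t)^{-\gamma}\int_{x>1/2}x\,g_t(dx).$$
As $t\uparrow T$, the lower limit of the integral is at least $\int_{x>1/2}x\,G(dx)$. This is positive, because $x^2G$ has mean 1. Also $M_2s^{-\gamma}\sim As^{\alpha-\gamma}\to\infty$. This contradicts (5.3) and proves (iii).

### 5.5. The critical distribution

Since $K\le2(1+x)(1+y)$ and $M_0+M_1$ is bounded, $t\mapsto f_t$ is Lipschitz in total variation. So $f_T$ exists.

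Let $e_R(x)=x^2e^{-x/R}$ and $U(t,R)=\langle e_R,f_t\rangle$ for $t\le T$. By scaling,
$$U=M_2(f)\,\langle e_{R/s},g\rangle,\qquad\partial_\sigma U=M_2(f)\,Q(g)[e_{R/s}].$$
We have $|e_\rho|+x|e_\rho'|\le C\rho^{3/4}x^{5/4}$. So for $g\in\mathcal A_1$, (2.2) and (4.1) give
$$|Q(g)[e_\rho]|\le C\rho^{3/4}\iint(x\wedge y)^\lambda(x\vee y)^{5/4}\,dg\,dg\le C\rho^{3/4}M_{\lambda/2+5/8}(g)^2\le C\rho^{3/4}.$$
Here we used $\lambda/2+5/8\ge\lambda-3/8$.

For $t$ near $T$ we have $M_2\le2As^\alpha$ and $d\log s/d\sigma\ge1$. Also $\alpha\le11/20$ for small $\varepsilon$. Integrating in $\sigma$ gives
$$|U(T,R)-U(t,R)|\le CA\,R^\alpha\big(R/s(t)\big)^{3/4-\alpha}.$$
Fix $\rho\in(0,1]$, take $R=\rho s(t)$ and let $t\uparrow T$. By (ii),
$$\limsup_{R\to\infty}\Big|\frac{U(T,R)}{AR^\alpha}-\Lambda(\rho)\Big|\le C_3\,\rho^{1/5},\qquad\Lambda(\rho):=\rho^{-\alpha}\langle e_\rho,G\rangle,$$
where $C_3$ depends only on $\eta$. Since $\rho$ is arbitrary, $U(T,R)/(AR^\alpha)$ has a finite limit $\Lambda_0$, and
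$$|\Lambda_0-\Lambda(\rho)|\le C_3\,\rho^{1/5}.$$
In particular $\Lambda_0=\lim_{\rho\to0}\Lambda(\rho)$, which does not depend on $f_0$.

It remains to show that $\Lambda_0>0$. Fix $\rho\le1$ with $C_3\rho^{1/5}\le1/4$. By (5.2) and (4.6),
$$\Lambda(\rho)=\rho^{-1/2}\int e^{-x/\rho}\,d\nu_0+O(\varepsilon)=(\rho+2)^{-1/2}+O(\varepsilon)\ge\tfrac12$$
for small $\varepsilon$. Thus $\Lambda_0\ge1/4$.

Karamata's theorem [8, XIII.5] states that, for a nonnegative measure $\mu$, the relation $\int e^{-x/R}d\mu\sim\Lambda_0R^\alpha$ implies $\mu((0,R])\sim\Lambda_0R^\alpha/\Gamma(1+\alpha)$. It holds both as $R\to\infty$ and as $R\to0$. Applying it to $A^{-1}x^2f_T$ and to $x^2G$ proves (iv), with $L=\Lambda_0/\Gamma(1+\alpha)$. ∎

## References

1. R. Alonso, V. Bagland, J. A. Cañizo, B. Lods, S. Throm, *One-dimensional inelastic Boltzmann equation: Regularity & uniqueness of self-similar profiles for moderately hard potentials*, arXiv preprint, November 2022.
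2. M. Bonacini, B. Niethammer, J. J. L. Velázquez, *Self-similar gelling solutions for the coagulation equation with diagonal kernel*, arXiv:1711.02966.
3. G. Breschi, M. A. Fontelos, *Self-similar solutions of the second kind representing gelation in finite time for the Smoluchowski equation*, Nonlinearity 27 (2014).
4. J. A. Cañizo, B. Lods, S. Throm, *Contractivity for Smoluchowski's coagulation equation with solvable kernels*, arXiv:2003.11848.
5. J. A. Cañizo, S. Throm, *The scaling hypothesis for Smoluchowski's coagulation equation with bounded perturbations of the constant kernel*, arXiv:1910.08015.
6. J. Eggers, M. A. Fontelos, *Anomalous dimensions of the Smoluchowski coagulation equation*, Phys. Rev. E 108 (2023), 064110.
7. M. Escobedo, S. Mischler, B. Perthame, *Gelation in coagulation and fragmentation models*, Comm. Math. Phys. 231 (2002).
8. W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.
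9. N. Fournier, *On gelation for the Smoluchowski equation*, arXiv:2501.03867.
10. N. Fournier, Ph. Laurençot, *Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels*, J. Funct. Anal. 233 (2006).
11. E. M. Hendriks, M. H. Ernst, R. M. Ziff, *Coagulation equations with gelation*, J. Stat. Phys. 31 (1983).
12. I. Jeon, *Existence of gelling solutions for coagulation-fragmentation equations*, Comm. Math. Phys. 194 (1998).
13. M. H. Lee, *A survey of numerical solutions to the coagulation equation*, J. Phys. A 34 (2001).
14. F. Leyvraz, *Scaling theory and exactly solved models in the kinetics of irreversible aggregation*, Phys. Rep. 383 (2003).
15. G. Menon, R. L. Pego, *Approach to self-similarity in Smoluchowski's coagulation equations*, Comm. Pure Appl. Math. 57 (2004), 1197–1232.
16. B. Niethammer, S. Throm, J. J. L. Velázquez, *A revised proof of uniqueness of self-similar profiles to Smoluchowski's coagulation equation for kernels close to constant*, arXiv:1510.03361.
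17. J. R. Norris, *Smoluchowski's coagulation equation: uniqueness, non-uniqueness and a hydrodynamic limit for the stochastic coalescent*, Ann. Appl. Probab. 9 (1999); arXiv:math/9801145.
18. R. Srinivasan, *Rates of convergence for Smoluchowski's coagulation equations*, arXiv:0905.3450.
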